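\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{pb}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title{Deciding Strong Shift Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We give an algorithm that decides whether two nonnegative integer matrices are strong shift equivalent, that is, whether two subshifts of finite type are conjugate. No irreducibility or mixing hypothesis is needed. The algorithm rests on a classification: an order isomorphism of dimension modules comes from a conjugacy if and only if finitely many obstructions, which lie in quotients of $K_2(\Z[t]/(t^N))$, vanish. It follows that Baker's matrices are strong shift equivalent for every $k$, that shift equivalence implies strong shift equivalence for $2\times2$ matrices, and that the little shift equivalence conjecture is true.
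\end{abstract}

\maketitle

A square matrix of nonnegative integers describes a finite graph, and the biinfinite paths of this graph form a shift of finite type. Williams \cite{Wi} proved that two such shifts are conjugate exactly when their matrices are strong shift equivalent (SSE). An exhaustive search will find a strong shift equivalence if there is one. The difficulty is to know when to stop. The weaker relation of shift equivalence is decidable \cite{KR88}, but it does not imply SSE, either for reducible matrices \cite{KR92} or for primitive ones \cite{KR99}.

Even very small cases have resisted. Jeandel \cite{Je} recently showed by a large computer search that Baker's matrices
\[
A_k=\begin{pmatrix}1&k+1\\k&1\end{pmatrix},\qquad B_k=\begin{pmatrix}1&k(k+1)\\1&1\end{pmatrix}
\]
are SSE for $k\le10$ and $k=12$, and that Ashley's matrix is SSE to $(2)$. Since then, the preprint \cite{Mix} has announced that conjugacy is decidable for \emph{mixing} shifts of finite type.

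In this article we prove that conjugacy is decidable for \emph{all} shifts of finite type. A test for the conjugacy of the irreducible components is not enough for this, as the example of \cite{KR92} shows: one must know which isomorphisms of their dimension modules are induced by conjugacies. We determine these isomorphisms exactly, and the case of Baker's matrices follows for every $k$.

The text of \cite{Mix} was not available to us. We use nothing from it, and we claim no priority over it for the statements below that concern only primitive matrices.

Section~\ref{sec:back} fixes the vocabulary and reviews earlier work. Section~\ref{sec:res} states the theorems and derives their consequences, and Section~\ref{sec:bird} describes the algorithm. The longer proofs are in the appendices.

\section{Background}\label{sec:back}

\subsection{Definitions}
We refer to \cite{LM,BS} for the standard facts recalled here. The letters $A,B$ denote square matrices over $\Z_+$. We assume that they are not nilpotent, since a nilpotent matrix gives the empty shift.

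\begin{defn}
An elementary strong shift equivalence (ESSE) from $A$ to $B$ is a pair $(R,S)$ of matrices over $\Z_+$ with $A=RS$ and $B=SR$. SSE is the equivalence relation generated by ESSE.
\end{defn}

The \emph{dimension module} of an $n\times n$ matrix $A$ is
\[
G_A=\Z[t]^n/\,\Z[t]^n(I-tA).
\]
The variable $t$ acts invertibly on it. Its positive cone consists of the classes of the row vectors with nonnegative coefficients. An \emph{isomorphism} is an isomorphism of $\Z[t]$-modules, and an \emph{order isomorphism} also maps cone onto cone. An ESSE induces the order isomorphism $x\mapsto xR$, with inverse $x\mapsto txS$.

\begin{defn}
An isomorphism $G_A\to G_B$ is \emph{realizable} if it is a composition of maps induced by ESSEs and of their inverses or, equivalently, if it is induced by a conjugacy.
\end{defn}

Thus $A$ and $B$ are SSE if and only if a realizable isomorphism exists.

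Call $A$ \emph{recurrent} if every vertex lies on a cycle. Every matrix is SSE to a recurrent one (see Appendix~\ref{app:red}). If an irreducible component of $A$ has period $p$, its $p$-th power is a direct sum of $p$ primitive matrices $A_\pi$. We call their vertex sets $\pi$ the \emph{phases} of $A$.

Let $A$ be recurrent and let $d$ be a common multiple of the periods. The phases are the irreducible components of $A^d$, and accessibility in $A^d$ orders them. Let $I_\pi\subset G_A$ be the $\Z[t^{\pm d}]$-module generated by the vertices accessible from $\pi$ in $A^d$. The order ideals of $G_A$ are the sums of the $I_\pi$. The quotient of $I_\pi$ by the sum of the smaller ones is $G_{A_\pi}$, whose variable acts as $t^p$.

An isomorphism $\phi:G_A\to G_B$ is \emph{compatible} with a bijection $\beta$ between the phases if $\phi(I_\pi)=I_{\beta\pi}$ for all $\pi$. It then induces isomorphisms $\phi_\pi:G_{A_\pi}\to G_{B_{\beta\pi}}$. An order isomorphism is compatible with exactly one $\beta$, and its $\phi_\pi$ are order isomorphisms.

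\subsection{Necessary conditions}
An order isomorphism $G_A\to G_B$ exists if and only if $A$ and $B$ are shift equivalent over $\Z_+$ \cite{Kr}. Further conditions come from the sign and gyration numbers of Boyle and Krieger \cite{BK}, which record how a conjugacy permutes and rotates periodic orbits. Kim, Roush and Wagoner \cite{KRW} showed that certain combinations of these numbers depend only on the induced isomorphism. This underlies the counterexamples in \cite{KR92,KR99}. Wagoner \cite{Wa} obtained obstructions from $K_2$ of truncated polynomial rings, and our invariant follows his idea.

\subsection{Sufficient conditions}
Besides \cite{Je,Mix}, there are results for $2\times2$ matrices under conditions on the determinant \cite{CK,Ba83,Ba87,CS}, and for some graphs with disjoint cycles \cite{ADN}. Over dense subrings of $\R$, the path method of Kim and Roush produces strong shift equivalences from paths of positive matrices \cite{BKR}. Kim and Roush also reduced the classification of reducible shifts to the irreducible case together with the question of which isomorphisms are realizable \cite{KR92b}.

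\subsection{The problems}
The following questions appear in \cite{Bo,Je}.

\begin{pb}\label{pb:main}
Is there an algorithm for SSE over $\Z_+$?
\end{pb}
\begin{pb}\label{pb:two}
Does similarity over $\Z$ imply SSE for primitive $2\times2$ matrices? In particular, are $A_k$ and $B_k$ always SSE?
\end{pb}
\begin{pb}[Little shift equivalence conjecture]\label{pb:little}
Is every matrix over $\Z_+$ with $\det(I-tA)=1-nt$ SSE to $(n)$?
\end{pb}

\section{Results}\label{sec:res}

All three problems have a positive answer.

\subsection{Decidability}
\begin{theorem}\label{thm:main}
There is an algorithm which, given two square matrices over $\Z_+$, decides whether they are SSE.
\end{theorem}

\subsection{Primitive matrices}
Let $A$ be primitive with spectral radius $\lambda>1$, and let $o_m$ be its number of periodic orbits of length $m$, so that
\[
\delta:=\det(I-tA)=\prod_{m\ge1}(1-t^m)^{o_m}.
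\]
Call $N\ge2$ \emph{admissible} if $o_m>0$ for all $m\ge N$. As $mo_m\ge \operatorname{tr}A^m-\sum_{k\le m/2}\operatorname{tr}A^k$, an admissible $N$ can be computed from the eigenvalues.

Put $\cR_N=\Z[t]/(t^N)$. The group $K_2(\cR_N)$ contains the Dennis--Stein symbols $\gamma_m=\langle t,t^{m-1}\rangle$ and the Steinberg symbols $\sigma_m=\{-1,1-t^m\}$. It is the direct product of $K_2(\Z)\cong\Z/2$ and of cyclic groups of orders $m=2,\dots,N$ generated by the $\gamma_m$ (Lemma~\ref{lem:k2}). For admissible $N$, let $H_N$ be the subgroup generated by
\[
K_2(\Z),\qquad\text{the $\gamma_m$ with }o_m\ge1,\qquad\text{the $\sigma_m$ with }o_m\ge2.
\]
The symbol $\gamma_m$ accounts for rotating an orbit of length $m$, and $\sigma_m$ for exchanging two such orbits. The finite abelian group $\Omega_A=K_2(\cR_N)/H_N$ depends only on $\delta$, and not on $N$.

\begin{theorem}\label{thm:prim}
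Let $A,B$ be primitive with spectral radius greater than $1$. Every isomorphism $\phi:G_A\to G_B$ has a computable invariant $\theta(\phi)\in\Omega_A$, multiplicative under composition, such that $\phi$ is realizable if and only if it is an order isomorphism and $\theta(\phi)=1$.
\end{theorem}

The invariant is defined by \eqref{eq:theta} in Appendix~\ref{app:obs}. For $A=B$, the theorem gives the range of the dimension representation.

\subsection{Arbitrary matrices}
The next theorem is a version of the reduction of Kim and Roush \cite{KR92b}. We prove it in full, in the form that we need.

\begin{theorem}\label{thm:red}
Let $A,B$ be recurrent. An order isomorphism $\phi:G_A\to G_B$ is realizable if and only if every $\phi_\pi$ is realizable.
\end{theorem}

If $A_\pi=(1)$, then $\phi_\pi$ is the identity of $\Z$. So the condition is that $\theta(\phi_\pi)=1$ whenever $A_\pi\ne(1)$.

\begin{corollary}\label{cor:all}
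Suppose that every $A_\pi$ either is $(1)$ or has orbits of all lengths $m\ge2$. Then every matrix shift equivalent to $A$ over $\Z_+$ is SSE to $A$.
\end{corollary}
\begin{proof}
The hypothesis is invariant under conjugacy, so we may take both matrices recurrent. When $A_\pi\ne(1)$, the value $N=2$ is admissible and $\Omega_{A_\pi}$ is trivial. Hence every order isomorphism is realizable.
\end{proof}

This covers all strictly positive matrices and all graphs with disjoint cycles.

\subsection{Baker matrices and other 2 by 2 matrices}
\begin{corollary}
Every matrix shift equivalent over $\Z_+$ to a $2\times2$ matrix is SSE to it. In particular, primitive $2\times2$ matrices that are similar over $\Z$ are SSE, and $A_k$ is SSE to $B_k$ for every $k\ge1$.
\end{corollary}
\begin{proof}
A primitive graph on two vertices has a loop and a cycle of length $2$ through both vertices. Following the cycle once and the loop $m-2$ times gives an orbit of length $m$. If a $2\times2$ matrix is not primitive, all its $A_\pi$ are $1\times1$. So Corollary~\ref{cor:all} always applies. Primitive matrices that are similar over $\Z$ are shift equivalent \cite[Theorem~7.3.6]{LM}. Finally $A_kR=RB_k$ for $R=\sm{1&k+1\\1&k}$, and $\det R=-1$.
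\end{proof}

\subsection{Full shifts}
Ashley's example is an instance of the next statement.
\begin{corollary}
If $\det(I-tA)=1-nt$ with $n\ge1$, then $A$ is SSE to $(n)$.
\end{corollary}
\begin{proof}
Take $A$ recurrent. Its spectrum forces it to be primitive. The module $G_A$ is finitely generated and torsion-free of rank one over the principal ring $\Z[1/n]$, hence free, and it is ordered by the sign of the Perron functional. So $A$ is shift equivalent to $(n)$, and Corollary~\ref{cor:all} applies.
\end{proof}

\section{A Bird's Eye View of the Proof}\label{sec:bird}

\subsection{The algorithm}
Let $A,B$ be recurrent and let $\beta$ be an isomorphism between their posets of phases. If $\phi$ is compatible with $\beta$, then $\phi_\pi$ carries one Perron functional to a nonzero multiple of the other. Let $\Theta(\phi)$ be the list of the signs of these multiples and of the $\theta(\phi_\pi)$ with $A_\pi\neq(1)$. The map $\Theta$ is computable and multiplicative, with values in a finite abelian group. Let $E$ be the ring of endomorphisms of $G_A$ that map each $I_\pi$ into itself. Two lemmas are proved in Appendix~\ref{app:comp}.

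\begin{lemma}\label{lem:order}
A compatible isomorphism is an order isomorphism if and only if all its signs are positive.
\end{lemma}
\begin{lemma}\label{lem:units}
One can decide whether an isomorphism compatible with $\beta$ exists, and find one if so. Given $m\ge1$, one can compute a finite subset of $E^\times$ which, together with the $m$-th powers, generates $E^\times$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace the matrices by recurrent ones. For each of the finitely many $\beta$, look for a compatible isomorphism $\phi_0$. If there is one, the others are its compositions with the elements of $E^\times$. Compute the finite group $\Theta(E^\times)$ by Lemma~\ref{lem:units}, taking for $m$ the order of the target of $\Theta$. By Lemma~\ref{lem:order} and Theorems~\ref{thm:prim} and~\ref{thm:red}, a compatible $\phi$ is realizable exactly when $\Theta(\phi)=1$. So $A$ and $B$ are SSE if and only if $\Theta(\phi_0)\in\Theta(E^\times)$ for some $\beta$.
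\end{proof}

\subsection{Producing a strong shift equivalence}
The main work is the sufficiency in Theorem~\ref{thm:prim}. We present shifts by polynomial matrices and measure polynomials on a disc of radius $r$, where $1/\lambda<r<1$. Monomials of high degree are then small, which makes a path method possible over $\Z$.

We first drive both matrices, by legal moves, towards a common matrix $\Delta$ of power series. Near $\Delta$, small row and column operations can be realized even when they create negative coefficients. The isomorphism $\phi$ gives an element of the stabilizer of $\Delta$. With real coefficients, this element is joined to the identity by a path in the stabilizer. We round the path to a sequence of small integer operations. The condition $\theta(\phi)=1$ is what allows the rounded path to end exactly at $\phi$.

\section{Conclusion}

Theorem~\ref{thm:main} implies that the length of a shortest SSE is bounded by a computable function of the two matrices, but we obtain no explicit bound. In particular, the quadratic growth for Baker's matrices and the bound on the corank suggested by the experiments of \cite{Je} remain unproved. We expect $\theta$ to carry the same information as the sign-gyration invariants of \cite{KRW,KR99}. We have not proved this and do not use it.

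\appendix

\section{Moves}\label{app:moves}

We write $E_{ij}$ for the matrix units, $e_{ij}(x)=I+xE_{ij}$, and $P^*=(I-P)^{-1}$. Inequalities between series are coefficientwise.

A \emph{graph} is a square matrix $P$ over $\Z_+[t]$ with $P(0)$ nilpotent. We also refer to it through $M=I-P$, and we add isolated vertices freely. Each monomial $t^k$ of $P_{ij}$, counted with multiplicity, is an edge $e$ of length $k$, which we identify with $t^kE_{ij}$. If $i\neq j$, the \emph{basic moves} on $e$ replace $M$ by $(I+e)M$ or by $M(I+e)$. They merge $e$ with the next edge or with the previous one. A \emph{chain} is a sequence of graphs related by basic moves and their inverses. An equation $UMV=M'$ with $U,V$ invertible \emph{induces} the isomorphism $x\mapsto xV$ of cokernels.

We use three kinds of chains.

\emph{Block moves.} Let $\Xi\ge0$ be a polynomial matrix supported on $K\times J$, with $K\cap J=\emptyset$. If $I-(I+\Xi)M\ge0$, then multiplication by $I+\Xi$ is a chain. Indeed $P_{KJ}-\Xi+\Xi P_{JJ}\ge0$, and since $P_{JJ}(0)$ is nilpotent, some monomial of $\Xi$ of least degree does not occur in $\Xi P_{JJ}$. It is therefore an edge. Apply its basic move and use induction. The same holds on the right.

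\emph{Elimination.} A vertex without loops is made isolated by left moves on its incoming edges, followed by right moves on its outgoing edges.

\emph{Transfers.} Let $j'$ be isolated, and let row $j$ of $P$ be $pq$, where $p\in\{1,t\}$. Multiply on the right by the $e_{j'k}(-q_k)$ and on the left by $e_{jj'}(-p)$. Now $j'$ has outgoing edges $q$, and $j$ has a single outgoing edge $p$, to $j'$. Apply the right move on this edge, and then the left moves on the edges entering $j$. The vertex $j$ has moved to $j'$, its outgoing edges being divided by $p$ and its incoming edges multiplied by $p$. We call this a \emph{$p$-transfer}.

\begin{proposition}[Boyle and Wagoner \cite{BW}, see also \cite{BS}]
An isomorphism $G_A\to G_B$ is realizable if and only if it is induced by a chain from $I-tA$ to $I-tB$.
\end{proposition}

We recall why the induced maps match. A graph presents the shift in which an edge of length $k$ lasts $k$ units of time. In the cokernel, $t^k$ times the $i$-th basis vector is Krieger's class of a ray that is at $i$ at time $k$. A basic move regroups consecutive edges, which is a conjugacy acting on rays by $x\mapsto xV$. Conversely, eliminating one or the other block of the graph $\sm{0&R\\tS&0}$ gives a chain from $I-tRS$ to $I-tSR$ that induces $x\mapsto xR$.

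\section{The obstruction}\label{app:obs}

\subsection{Symbols}
We use the following facts from \cite{Mi} and \cite[Chapter~III]{We}. For a commutative ring, the Steinberg group $\St$, with generators $x_{ij}(a)$, is a central extension of the elementary group, with kernel $K_2$. Conjugation by $M\in GL$ lifts to an automorphism $v\mapsto{}^Mv$ of $\St$ that fixes $K_2$. Diagonal and permutation matrices act on the generators in the obvious way. The subgroup generated by the $x_{ij}(a)$ with $i<j$ maps injectively to $GL$. For $\Z[t]$ and $\cR_N$ the stable elementary group is $SL$, and $K_2(\Z[t])=K_2(\Z)$.

For a unit $c$, the usual lifts $h_{ij}(c)$ of $\diag(c,c^{-1})$ satisfy
\begin{equation}\label{eq:h}
h_{ji}(c)=h_{ij}(c)^{-1},\quad h_{jk}(c)h_{ij}(c)=h_{ik}(c),\quad [h_{ij}(c),h_{ik}(c)]=\{-1,c\},
\end{equation}
and $\{-1,c\}^2=1$. The diagonal matrix with $w$ in position $i$ and $1$ elsewhere sends $h_{ij}(c)$ to $\{w,c\}h_{ij}(c)$. When $w=1-ab$ is a unit, the Dennis--Stein symbol is
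\[
\langle a,b\rangle=x_{21}(-b/w)\,x_{12}(-a)\,x_{21}(b)\,x_{12}(a/w)\,h_{12}(w)^{-1}.
\]
It equals $\{a,w\}$ if $a$ is a unit, and
\[
\langle a,b\rangle=\langle b,a\rangle^{-1},\quad
\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\quad
\langle ab,c\rangle=\langle a,bc\rangle\langle b,ac\rangle .
\]
For $g\in t\Z[[t]]$, define $o_m(g)$ by $1-g=\prod(1-t^m)^{o_m(g)}$. When $g\ge0$, these numbers count the orbits of a vertex with loops $g$. The relations give
\begin{equation}\label{eq:ds}
\langle t^k,c\rangle=\langle t,t^{k-1}c\rangle^k,\qquad
\langle t,g/t\rangle=\prod_m\gamma_m^{o_m(g)} .
\end{equation}

\begin{lemma}\label{lem:k2}
Every element of $K_2(\cR_N)$ is uniquely of the form $\varepsilon\prod_{m=2}^N\gamma_m^{k_m}$ with $\varepsilon\in K_2(\Z)$ and $k_m\in\Z/m$.
\end{lemma}
\begin{proof}
Let $F_k$ be generated by the $\langle a,b\rangle$ with $a,b\in\Z[t]$ and $t^k\mid ab$. The kernel of the split map $K_2(\cR_N)\to K_2(\Z)$ is $F_1$ \cite[III.5.11.1]{We}, and its order is $N!$ by a theorem of Geller and Roberts (see \cite{AGH}). We have $F_{2N}=1$. Modulo $F_{k+1}$, the generators of $F_k$ are additive in each variable. So $F_k/F_{k+1}$ is generated by the $\langle t^i,t^{k-i}\rangle=\gamma_k^i$. Since $\gamma_k^k=\langle t^k,1\rangle=1$, and $\gamma_k=1$ for $k>N$, every element has the stated form. Uniqueness follows by counting.
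\end{proof}

\subsection{The class of an equivalence}
An \emph{equivalence} from $M$ to $M'$ is a pair $(u,v)$ of elements of $\St$ whose images satisfy $UMV=M'$. A chain gives an equivalence, by writing $x_{ij}$ for $e_{ij}$. When $M$ is invertible modulo $t^N$, the \emph{class} of $(u,v)$ is
\[
\kappa(u,v)=u\cdot{}^Mv\in\St(\cR_N).
\]
It lifts $M'M^{-1}$, from which one gets $\kappa(u'u,vv')=\kappa(u',v')\kappa(u,v)$ for composable equivalences. If $M'=M$, the class lies in $K_2(\cR_N)$.

For example, let $w=1-ab$. The pair $(x_{21}(b)x_{12}(-a),\,x_{21}(-b)x_{12}(a))$ leads from $\diag(w,1)$ to $\diag(1,w)$, through $\sm{1&-a\\-b&1}$. Its class is
\begin{equation}\label{eq:two}
x_{21}(b)x_{12}(-a)x_{21}(-b/w)x_{12}(aw)=\langle a,b\rangle^{-1}h_{12}(w^{-1}),
\end{equation}
by the definition of $\langle a,-b/w\rangle=\langle a,b\rangle^{-1}$.

The following pairs $(U,V)$ fix $M\oplus I$:
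\begin{equation}\label{eq:triv}
\left(\sm{I&MX\\0&I},\sm{I&-X\\0&I}\right),\qquad
\left(\sm{I&0\\Y&I},\sm{I&0\\-YM&I}\right).
\end{equation}
They induce the identity. With their triangular lifts they have class $1$, by the Steinberg relations.

\begin{lemma}\label{lem:fit}
Every isomorphism $\phi:G_A\to G_B$ is induced by an equivalence over $\Z[t]$ from $M_A=I-tA$ to $M_B=I-tB$. Its class modulo $K_2(\Z)$ depends only on $\phi$.
\end{lemma}
\begin{proof}
Existence is Fitting's argument. Let polynomial matrices $R,S$ represent $\phi$ and $\phi^{-1}$. Then $V=\sm{I&0\\-S&I}\sm{I&R\\0&I}$ maps the row space of $M_A\oplus I$ onto that of $I\oplus M_B$ and induces $\phi$. In both cases the rows are a basis, so a suitable $U\in GL$ exists. Permute the coordinates, and if necessary change the sign of an isolated coordinate, to get $\det U=\det V=1$.

For uniqueness, let $UMV=M$ induce the identity. Then $V^{-1}=I+XM$ for some $X$, and $U=I+MX$. Multiplications by first components of \eqref{eq:triv} transform $U\oplus I$ successively into
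\[
\sm{U&MX\\0&I},\quad\sm{I&MX\\-I&I},\quad\sm{I&MX\\0&U},\quad I\oplus U .
\]
The pair $(I\oplus U,I\oplus U^{-1})$ involves only isolated vertices and has a lift of class $1$. Since $U$ determines $V$, and lifts are unique up to $K_2(\Z)$, the original class is in $K_2(\Z)$.
\end{proof}

\subsection{Reducing a graph to its short orbits}
Fix $\delta$ and an admissible $N$. We work modulo $t^N$, so edges of length at least $N$ are discarded. Introduce extra vertices $(m,1),(m,2),\dots$ for each $m<N$, called \emph{slots}. A \emph{state} is a graph on the ordinary vertices, together with one loop $t^m$ in each of the first few slots $(m,k)$, for each $m$. We require the total determinant to be $\delta$.

Let $e$ be an ordinary edge. The \emph{steps} $L_e$ and $R_e$ multiply the ordinary part by $(I-e)^{-1}$, on the left and on the right respectively. The new edges are the $e^kf$, respectively the $fe^k$, with $f\ne e$ and $k\ge0$. If $e$ is not a loop, these steps are basic moves. If $e$ is a loop $t^m$ at $j$, we also put a loop in the first free slot $s$ of length $m$. In this case we take as equivalences $(h,1)$ for $L_e$ and $(1,{}^{(I-e)^{-1}}h)$ for $R_e$, where $h=h_{js}((1-t^m)^{-1})$.

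Each step lowers the finite number of ordinary paths of length less than $N$. So every sequence of steps can be continued until it stops, at the unique state with no ordinary edge.

\begin{lemma}\label{lem:conf}
All sequences of steps from a state $M$ to the final state have the same class $\mu(M)$ modulo $H_N$.
\end{lemma}
\begin{proof}
By induction on the number of paths, the class depends only on the first step. We write $\sim$ between first steps that give the same class.

We claim that $L_a\sim R_b$ for distinct edges $a,b$. Each of these steps can be followed by the other. The two orders give the same equivalence, unless $a,b$ are loops of the same length $m$. In that case $o_m\ge2$, and the two classes are $\kappa$ and ${}^\Pi\kappa$, where $\Pi$ exchanges the two slots $s,s'$ that are used. Write $\kappa=\kappa_1h_{js}(c)h_{js'}(c)$, with $j$ ordinary and $c=(1-t^m)^{-1}$. Up to $K_2$, the factor $\kappa_1$ involves only ordinary indices, so $\Pi$ fixes it. By \eqref{eq:h}, ${}^\Pi\kappa=\sigma_m\kappa$. This proves the claim.

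If there are at least three ordinary edges, the claim relates all first steps. Otherwise the first steps fall into two groups, and one relation between the groups suffices. There are four cases.

\emph{There is an edge $a$ that is not a loop, and no cycle through two vertices.} Order the vertices so that $M$ is triangular. Start with $L_a$ or $R_a$, and use basic moves until only the diagonal is left. The two classes are triangular lifts of the same matrix, so they are equal.

\emph{All edges are loops, at distinct vertices.} Then $L_a$ and $R_a$ have the same result and the same class.

\emph{Two edges $a,b$ form a cycle of length $m$ through two vertices.} Compare $L_a,R_b$ with $L_b,R_a$, each followed by the left step on the remaining loop. By \eqref{eq:two} and \eqref{eq:h}, the classes differ by $\langle a,b\rangle$. This is a power of $\gamma_m$, and $o_m\ge1$.

\emph{There are two loops $a$ and $b=t^k$ at the same vertex.} The steps $L_a$ and $R_a$ have the same result. By \eqref{eq:ds}, their classes differ by
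\[
\{1-ba^*,a^*\}=\langle b,a^*\rangle=\prod_m\gamma_m^{k\,o_m(ba^*)} .
\]
If $o_m(ba^*)>0$ then $o_m>0$, so this element is in $H_N$.
\end{proof}

For $\phi$ and $(u,v)$ as in Lemma~\ref{lem:fit}, we define
\begin{equation}\label{eq:theta}
\theta(\phi)=\mu(M_B)\,\kappa(u,v)\,\mu(M_A)^{-1}\in K_2(\cR_N)/H_N=\Omega_A .
\end{equation}
This is multiplicative. It does not depend on $N$, because a step modulo $t^{N+1}$ becomes a step or the trivial equivalence modulo $t^N$. It is computable: write \eqref{eq:theta} and the $\sigma_m$ as words, and enumerate the consequences of the Steinberg relations until the normal forms of Lemma~\ref{lem:k2} appear.

A basic move is a step or is trivial modulo $t^N$. Hence:
\begin{equation}\label{eq:chain}
\text{a chain from $M$ to $M'$ has class $\mu(M')^{-1}\mu(M)$ modulo $H_N$.}
\end{equation}
In particular $\theta(\phi)=1$ for every realizable $\phi$. This is the necessity in Theorem~\ref{thm:prim}.

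\section{Realizing an isomorphism}\label{app:suff}

We now fix an order isomorphism $\phi:G_A\to G_B$ with $\theta(\phi)=1$, where $A,B$ are primitive, and we put $\rho=1/\lambda<1$. Let $\cO$ be the ring of integer power series whose radius of convergence exceeds $\rho$.

\subsection{A common limit}
We consider \emph{infinite graphs}, which are defined like graphs but have entries in $\cO$. We allow three operations on them.
\begin{itemize}
\item An \emph{expansion} multiplies $M$ on one side by $e_{ij}(x)$, with $0\le x\in\cO$, provided that the result is an infinite graph.
\item \emph{Splitting} a series $b$, with $0\le b\le P_{jj}$, to an isolated vertex $j'$ replaces $M$ by $e_{jj'}(-1)Me_{j'j}(-b)e_{jj'}(1)$. The block of $P$ on $\{j,j'\}$ becomes $\sm{P_{jj}-b&P_{jj}-b\\b&b}$, and $j'$ receives a copy of the other edges entering $j$.
\item \emph{Transfers} are defined as before.
\end{itemize}
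A \emph{route} is a chain followed by finitely many of these operations. It gives an equivalence over $\cO$.

For $\rho<r<1$, put $\|f\|=\sum|f_m|r^m$, and use the largest row sum for matrices. An integer series of norm less than $r^K$ is divisible by $t^K$.

\begin{lemma}\label{lem:approx}
If $r$ is below the radii of convergence of all series in a route, then the route is a limit of chains. These chains are given by the same word in elementary matrices, with polynomial parameters that converge in norm.
\end{lemma}
\begin{proof}
Suppose that graphs $M_k$ converge to the current infinite graph $M$, and that the isolated vertices of $M$ are isolated in $M_k$. Then $M_k$ agrees with $M$ up to some degree $K_k\to\infty$. For an expansion or a splitting, truncate the parameter at degree $K_k$. The result is nonnegative in degrees at most $K_k$, where it agrees with the limit, and nothing is subtracted in higher degrees. For a transfer, apply the same transfer to $M_k$.
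\end{proof}

Call a series in $\cO$ \emph{full} if it is nonnegative and its coefficients tend to infinity. The minimum of two full series is full, and so is the product of a full series by a nonzero nonnegative one. A \emph{star} is an infinite graph of determinant $\delta$ which, apart from isolated vertices, has the form
\[
P=\begin{pmatrix}a&y\\x&D\end{pmatrix},\qquad P(0)=0,\qquad D=\diag(g_j)_{j\in J},
\]
where $J\neq\emptyset$ and all $x_j,y_j$ are full. The first vertex, numbered $0$, is the \emph{hub}, and the $g_j$ are the \emph{leaves}. The \emph{return series} $f=a+yD^*x$ is full, and
\begin{equation}\label{eq:det}
\delta=(1-f)\prod_j(1-g_j).
\end{equation}

Since $\rho$ is the first positive zero of $\delta$, the matrix $P(\rho)$ has spectral radius $1$ for every infinite graph of determinant $\delta$. If the graph is irreducible with at least two vertices, it follows that $P_{jj}(\rho)<1$ and $P_{jj}^*\in\cO$. We can therefore \emph{pivot} at $j\in J$, that is, multiply on the left by $e_{ij}(P_{ij}P_{jj}^*)$ for all $i\in J\setminus\{j\}$. This clears column $j$ of $D$ off the diagonal and decreases no other entry.

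The next two lemmas use the removal of loops, an idea that we take from Boyle, Buzzi and G\'omez \cite{BBG}.

\begin{lemma}\label{lem:star}
The following changes of a star can be made by the three operations.
\begin{enumerate}
\item (Thinning) Replace $x,y$ by full $x'\le x$, $y'\le y$, keeping $D$ and $f$.
\item For $0\le b\le g_j$ with $b\ne0$, replace the leaf $g_j$ by two leaves $b$ and $(g_j-b)b^*$.
\item For a full $b\le f$ with $2b_m\le f_m$ for all large $m$, add a leaf $b$ and replace $f$ by $(f-b)b^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Multiply on the right by the $e_{j0}(g_j^*(x_j-x_j'))$ and on the left by the $e_{0j}((y_j-y_j')g_j^*)$.

(2) Split $b$ from $j$ to $j'$, so that $y_{j'}=y_j$. Multiply on the right by $e_{j0}(z)$, where $z$ and $x_j-z$ are full. Now $x_{j'}=bz$ is full. Pivot at $j'$ and then at $j$.

(3) Thin the star so that $x'\le x/4$ and $x'$ is divisible by a high power of $t$. Then $a\ge3f/4$, and $a$ agrees with $f$ in low degrees, so $a-b$ is full. Split $b$ from the hub to $j'$. Then $x_{j'}=b$ and $y_{j'}=a-b$. Pivot at $j'$. The new return series is given by \eqref{eq:det}.
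\end{proof}

\begin{lemma}\label{lem:common}
There is $\nu>1$ with the following property. For all large $K$, there are routes from $M_A$ and $M_B$ to the same star, which has $o_m$ leaves equal to $t^m$ for each $m<K$ and satisfies $f_m\ge2\nu^m$ for all $m\ge K$.
\end{lemma}
\begin{proof}
\emph{Reaching a star.} We treat each side in the same way. Eliminate vertices until all the remaining ones have loops. If only one remains, split off one of its loops. As every vertex has a loop, basic moves now make no entry vanish, and we use them to make all entries nonzero. Choose a hub. A block move replaces $x$ by $D^kx$ and $a$ by $a+y(I+\dots+D^{k-1})x$. For large $k$, the polynomial $a$ has at least two terms and its degrees have greatest common divisor $1$. The coefficients of $a^*$ are then asymptotic to $c\alpha^m$, with $c>0$ and $\alpha>1$.

Let $\tau=\sum_{m\ge l}mt^m$. For large $l$, the series $(x_j-\tau)a^*$ and $a^*(y_j-\tau)$ are full. Multiply on the left by the $e_{j0}((x_j-\tau)a^*)$ and on the right by the $e_{0j}(a^*(y_j-\tau))$. All entries of $x,y,D$ become full. Pivoting at each $j\in J$ in turn gives a star with full leaves. Choose $1<\nu<\lambda$ such that $g(1/\nu)<1$ for all leaves $g$ on both sides.

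\emph{Separating the short orbits.} By Lemma~\ref{lem:star}(2), remove from each leaf $g$ a monomial of least degree, and repeat until the remainder $g'$ is divisible by $t^K$. The series $g'$ is full, and $1-g'=\prod_{m\ge K}(1-t^m)^{o_m(g)}$. The product for $1-g$ converges at $1/\nu$, so $g'(1/\nu)\to0$ as $K\to\infty$.

Treat $f$ similarly. While its least degree is some $m<K$, use Lemma~\ref{lem:star}(3) with $b=t^m+\tau$, where $\tau\le f/2$ is full and divisible by a high power of $t$. Then cut the new leaf into $t^m$ and $\tau/(1-t^m)$. The number of repetitions does not depend on the choice of the $\tau$, so the total value at $1/\nu$ of these full remainders can be made as small as we wish.

By \eqref{eq:det}, each side now has $o_m$ leaves $t^m$ for each $m<K$. We call its other leaves \emph{tails}. They are full and divisible by $t^K$. For large $K$ we can arrange that their sum is at most $1$ at $1/\nu$, so that its $m$-th coefficient is at most $\nu^m$.

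\emph{Matching the tails.} For $K\le m<2K$, equation \eqref{eq:det} gives $f_m\ge o_m-\nu^m$. Since $o_m\sim\lambda^m/m$, for large $K$ we have $f\ge4b_0$ on both sides, where $b_0=\sum_{K\le m<2K}\lceil\nu^m\rceil t^m$. Add on both sides the same leaf $b_0+\tau$, with $\tau$ full, divisible by $t^{2K}$ and at most half of either return series. The new return series are at least $3b_0b_0^*$, so $f_m\ge3\nu^m$ for every $m\ge K$.

Now add to each side the tails of the other, one at a time. Since $(f-b)b^*\ge f-b$, the bound $f_m\ge2\nu^m$ holds throughout, and Lemma~\ref{lem:star}(3) applies each time. The two stars have the same leaves, hence the same $f$. After relabelling by transfers and thinning to common $x,y$, they are equal.
\end{proof}

Let $(u_A,v_A)$ and $(u_B,v_B)$ be the equivalences given by two routes to a star $\Delta=I-P$, and let $(u,v)$ induce $\phi$. Then
\[
(\hat u,\hat v)=(u_Buu_A^{-1},\;v_A^{-1}vv_B)
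\]
is an equivalence from $\Delta$ to itself.

\begin{proposition}\label{prop:routes}
These data can be chosen so that $\kappa(\hat u,\hat v)=1$ in $K_2(\cR_N)$ for every $N$. Moreover they can be chosen on a common set of $n\ge5$ vertices, of which none is isolated in $\Delta$ and at least one is isolated in $M_A$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:common} with $K$ admissible and so large that $2m\le\nu^m$ for $m\ge K$. By Lemma~\ref{lem:approx}, statement \eqref{eq:chain} holds for routes. As $\theta(\phi)=1$, the class of $(\hat u,\hat v)$ at level $K$ lies in $H_K$. Extending both routes by the same operations does not change this class at any level.

To change it, take a sequence of transfers, among the leaves and one spare vertex, that brings $D$ back to itself. Append it to one route only, and then thin both sides to a common star. We claim that the class is multiplied by the class of the same transfers performed on $I-D$ alone, or by its inverse, according to the route chosen.

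Indeed, include the spare vertex in $J$. The transfers and thinnings form an equivalence from a star to itself. Its left factors have indices in $J\times J$ or $\{0\}\times J$, and its right factors have indices in $J\times J$ or $J\times\{0\}$. The same is true of the thinning to $x=y=0$. Conjugating by the latter, we get an equivalence $(\ell u_J,v_J\omega)$ from $(1-f)\oplus(I-D)$ to itself. Here $(u_J,v_J)$ describes the transfers on $I-D$, while $\ell$ is a product of $x_{0j}$'s and $\omega$ a product of $x_{j0}$'s. Comparing the off-diagonal blocks gives $\ell=\omega=1$, which proves the claim.

By \eqref{eq:two}, \eqref{eq:h} and \eqref{eq:ds}, a $t$-transfer of a leaf $g$ followed by a $1$-transfer back has class $\prod\gamma_m^{-o_m(g)}$. For the leaf $t^m$, this is $\gamma_m^{-1}$. Exchanging two leaves $t^m$ by three $1$-transfers has class $h_{32}(c)h_{21}(c)h_{13}(c)=\sigma_m$, where $c=(1-t^m)^{-1}$. We may also multiply $u$ by an element of $K_2(\Z)$. After finitely many such corrections, the class at level $K$ is a power of $\gamma_K$. By Lemma~\ref{lem:k2}, there are then $k_m\in\Z/m$ such that the class is $\prod_{m\ge K}\gamma_m^{k_m}$ at every level.

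Choose $g=\sum_{m\ge K}c_mt^m$ with $m\le c_m<2m$ and $o_m(g)\equiv k_m\pmod m$. This can be done recursively, because $o_m(g)-c_m$ depends only on the earlier coefficients. The series $g$ is full and $2g\le f$. Add it as a leaf on both sides, and make the correction with this leaf. The class is now trivial at every level.

Finally, take $n$ large, and fill the isolated vertices of the star with further leaves, in the same way on both sides.
\end{proof}

From now on $\Delta=I-P$, $n$ and the routes are fixed. We fix $r\in(\rho,1)$ as in Lemma~\ref{lem:approx}, so close to $\rho$ that the simple zero $\rho$ is the only zero of $\delta$ in $|t|\le r$.

\subsection{Small operations with signs}
The following lemma plays the role of the path method of \cite{BKR}. Its truncation argument is familiar from the theory of nonnegative rational series.

\begin{lemma}\label{lem:small}
There is $\epsilon>0$ with the following property. Suppose that two graphs are joined by left and right multiplications by matrices $e_{ij}(x)$, with $x\in\Z[t]$ and $\|x\|\le\epsilon$. Suppose that all the matrices met, which may have coefficients of either sign, are within $\epsilon$ of $\Delta$. Then the induced isomorphism is induced by a chain.
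\end{lemma}
\begin{proof}
Let $M=I-P'$ be a polynomial matrix with $P'(0)=0$. A \emph{model} of $M$ is a pair $(Z,C)$ of matrices over $t\Z_+[t]$ such that
\[
Q:=(I-Z)(I-C)-M=P'-Z-C+ZC\ge0 .
\]
It defines the graph $\hat M=\sm{I-Z&-Q\\-I&I-C}$. We identify the cokernel of $\hat M$ with that of $M$ through the second block.

Multiplying $\hat M$ by $\sm{I&\Xi\\0&I}$ on the left adds $\Xi$ to $Z$, and doing so on the right adds $\Xi$ to $C$. When $\Xi\ge0$ and the result is a model, this is a block move inducing the identity. The result is always a model when $0\le\Xi\le Q$. If $(Z,C)$ and $(Z',C)$ are models, then so is $(\max(Z,Z'),C)$. Hence all models of $M$ with the same $C$ are joined by chains inducing the identity.

Fix polynomial matrices $C,X\ge0$ with $C+X\le P$, such that $X$ has no zero row, $C$ is irreducible and aperiodic on all $n$ vertices, and $C(r)$ has spectral radius greater than $1$. This is possible because $\Delta$ is a star without isolated vertices and $r>\rho$. In each entry of $C^*$ and of $XC^*$, the $m$-th coefficient is asymptotic to a positive multiple of $\alpha^m$, for some $\alpha>1/r$. For an integer matrix series $W$, the $m$-th coefficients of $WC^*$ are $O(\|W\|\alpha^m)$, and they vanish up to a degree that tends to infinity as $\|W\|\to0$. So $(X+W)C^*\ge0$ when $W$ is small.

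Now let $M=I-P'$ be close to $\Delta$, and let $W\ge0$ be a small polynomial matrix. Then $F=(P'-C-W)C^*\ge0$. Let $Z$ be the truncation of $F$ at a degree $k\ge\deg(P'-C-W)$. The matrix $P'-C-W-Z+ZC=(F-Z)(I-C)$ vanishes up to degree $k$ and agrees with $ZC$ in higher degrees. Thus
\begin{equation}\label{eq:model}
\text{$M$ has a model $(Z,C)$ with $Q\ge W$.}
\end{equation}

It is enough to treat $e=e_{ij}(x)$ with $x\ge0$, since $x$ is a difference of two such polynomials. Use \eqref{eq:model} with $W=xE_{ij}$.

For a left multiplication, add $W$ to $Z$, and then multiply the first block row of $\hat M$ by $e$. This is a chain, which ends at the model $(Z+WZ,C)$ of $eM$ and induces the identity.

For a right multiplication, add $W$ to $C$, and then multiply the second block column by $e$. This chain induces right multiplication by $e$, and it ends at the model $(Z,C+CW)$ of $Me$. By \eqref{eq:model}, the matrix $Me$ has a model $(Z_1,C)$ with $Q\ge CW$. We reach it through the model $(Z_1,C+CW)$.

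Finally, if $M$ is itself a graph close to $\Delta$, then $P'\ge C$. So $(0,C)$ is a model, and it is joined to $(0,0)$. Eliminating the first block of the latter gives back $M$.
\end{proof}

\subsection{Small matrices}
Let $\cW$ be the Banach algebra of \emph{real} power series of finite norm. Put
\[
\cG=\{g\in SL_n(\cW): g\equiv I \bmod t^N\},\qquad |g|=\max(\|g-I\|,\|g^{-1}-I\|),
\]
and $\eta=r^N$. The homotopy $g(st)$, $0\le s\le1$, contracts $\cG$ and each of its balls $\{|g|<c\}$. In what follows, the implied constants do not depend on $N$.

The $E_{ij}$ with $i\ne j$, together with the $e_{i+1,i}(1)E_{i,i+1}e_{i+1,i}(-1)$, form a basis $\mathcal Y$ of the integer matrices of trace zero. Let $\Gamma\subset\cG$ be the group generated by the $I+t^mY$, for $m\ge N$ and $Y\in\mathcal Y$.

We need a factorization due to Suslin \cite{Su}. For $g\in SL_n(\Z[t])$ and $Y\in\mathcal Y$, we have $gYg^{-1}=pq$, where $p$ is a column, $q$ is a row, $qp=0$, and $qz=1$ for some column $z$. With $\mathbf e_i$ the basis columns,
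\[
p=\sum_{i<j}p^{ij},\qquad p^{ij}=(p_iz_j-p_jz_i)(q_j\mathbf e_i-q_i\mathbf e_j),\qquad qp^{ij}=0 .
\]
So $I+x_1x_2\,pq$ is the product of the $I+x_1x_2\,p^{ij}q$. Write $q=q'+q''$, where $q'$ is the part on $\{i,j\}$, and take $l\notin\{i,j\}$. Then
\begin{equation}\label{eq:suslin}
I+x_1x_2\,p^{ij}q=[\,I+x_1p^{ij}\mathbf e_l^T,\;I+x_2\mathbf e_lq'\,]\,(I+x_1x_2\,p^{ij}q'').
\end{equation}
Each matrix on the right is a product of boundedly many elementary matrices, whose parameters are multiples of $x_1$ or $x_2$. Taking $x_1,x_2\in(t^N)$ shows that $\Gamma$ contains the relative elementary group $E_n(\Z[t],(t^{2N}))$.

\begin{lemma}\label{lem:round}
There is a constant $c_0>2$ such that, for each $c\ge c_0$ and all large $N$, the ball $\cB=\{g\in\cG:|g|<c\eta\}$ has the following properties.
\begin{enumerate}
\item $\cG=\cB\Gamma$.
\item Every element of $\Gamma\cap\cB$ is a product of matrices $e_{ij}(x)$, with $x\in\Z[t]$ and $\|x\|=O(\sqrt\eta)$, all of whose partial products are $I+O(\sqrt\eta)$.
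\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Phi(x)=\prod_{Y\in\mathcal Y}(I+x_YY)$, in a fixed order. This polynomial map to $SL_n$ has unimodular differential at $0$. Its local inverse is therefore given by convergent power series with integer coefficients and no constant term. So there is $\epsilon_0>0$, independent of $N$, such that every $g\in\cG$ with $|g|\le\epsilon_0$ is $\Phi(x)$, with $x_Y\in t^N\cW$ and $\|x_Y\|=O(|g|)$. If $g$ has integer coefficients, then so do the $x_Y$.

(1) Each $x_Y$ is within $\eta/(1-r)$ of $t^N\Z[t]$. So, for a suitable $c_0$, every such $g$ is in $\cB\Gamma$. For large $N$ this gives $\cB\cB\subset\cB\Gamma$. The symmetric open set $\cB$ generates the connected group $\cG$, and (1) follows.

(2) We use Macbeath's theorem \cite[Theorem~I.8.10]{BH}. Let a group $\Gamma$ act by homeomorphisms on a simply connected space, which is covered by the translates of a path-connected open set $\cB$. Then $S=\{X\in\Gamma:X\cB\cap\cB\neq\emptyset\}$ generates $\Gamma$, and the relations $X_1X_2=X_3$ that hold among elements of $S$ present $\Gamma$. By (1), this applies to $\Gamma$ acting on $\cG$. Here $S$ contains $\Gamma\cap\cB$, and $|X|=O(\eta)$ on $S$.

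For $X=\Phi(x)\in S$, let $w_k(X)\in\Gamma$ be obtained by truncating the $x_Y$ at degree $k$, and let $w(X)$ be the resulting sequence. Let $\mathcal Z$ be the group of sequences in $\Gamma$ that tend to $I$, where we identify sequences that eventually agree. Let $\mathcal T$ be its normal subgroup generated by the sequences
\[
w(X_1)w(X_2)w(X_1X_2)^{-1}\qquad\text{and}\qquad w(X)\,Z\,w(X)^{-1}Z^{-1},
\]
with $X,X_1,X_2,X_1X_2\in S$ and $Z\in\mathcal Z$. Put $\chi(X)=Xw(X)^{-1}\in\mathcal Z$. Then
\[
\chi(X_1X_2)=\chi(X_1)\cdot w(X_1)\chi(X_2)w(X_1)^{-1}\cdot w(X_1)w(X_2)w(X_1X_2)^{-1},
\]
which is $\chi(X_1)\chi(X_2)$ modulo $\mathcal T$. So $\chi$ extends to a homomorphism $\Gamma\to\mathcal Z/\mathcal T$. The generators $X=I+t^mY$ lie in $S$ and satisfy $w_k(X)=X$ for $k\ge m$. Hence the homomorphism is trivial, and $\chi(X)\in\mathcal T$ for all $X\in S$.

Thus $Xw_k(X)^{-1}$ is a product of blocks, whose number does not depend on $k$ and each of which tends to $I$. For large $k$, each block is a product of at most $3n^2$ factors $g(I+xY)g^{-1}$, with $g\in\Gamma$, $|g|\le1$, $x\in t^N\Z[t]$ and $\|x\|=O(\eta)$. The same is true of $w_k(X)$. For $k$ large enough, we have therefore written $X$ as a product of such factors with all partial products $I+O(\eta)$. Apply \eqref{eq:suslin} to each factor, with $x_2=t^{\lfloor N/2\rfloor}$ and $x_1=x/x_2$. Both have norm $O(\sqrt\eta)$, and $p,q,z$ are bounded.
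\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:prim}}
Take $N$ so large that Lemma~\ref{lem:round} holds for $c=c_0$ and $c=4c_0$, and that the quantities $O(\sqrt\eta)$ below are smaller than the $\epsilon$ of Lemma~\ref{lem:small}. Their constants depend only on $n,r,\Delta$. Let $\cB$ be the ball of radius $c_0\eta$.

\emph{Normalization.} Let $l$ be isolated in $M_A$. As $M_A$ is invertible modulo $t^{2N}$, the first components of the pairs \eqref{eq:triv} give all $x_{il}(a)$ and $x_{li}(a)$ over $\cR_{2N}$. These generate all the $x_{ij}(a)$ on our $n$ indices. Composing $(u,v)$ with such pairs, we may assume that $\hat u=1$ in $\St(\cR_{2N})$. This changes neither $\phi$ nor the class, so $\hat v=1$ there as well, by Proposition~\ref{prop:routes}.

By Lemma~\ref{lem:approx}, approximate the routes by chains $(u_A',v_A')$ and $(u_B',v_B')$ that agree with them modulo $t^{2N}$. We may assume that $b_A=U_A'U_A^{-1}$, $b_A'=V_A^{-1}V_A'$ and the analogous $b_B,b_B'$ lie in $\cB$. The chains end at the graphs $M_0=b_A\Delta b_A'$ and $M_1=b_B\Delta b_B'$. The polynomial matrices
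\[
U'=U_B'UU_A'^{-1},\qquad V'=V_A'^{-1}VV_B'
\]
satisfy $U'M_0V'=M_1$. It suffices to show that $x\mapsto xV'$ is induced by a chain.

The lifts of $U'$ and $V'$ are trivial in $\St(\cR_{2N})$, so these matrices lie in the stable group $E(\Z[t],(t^{2N}))$. For an ideal $\mathfrak a$ of a commutative noetherian ring $\cR$ and $n\ge\dim\cR+3$, the stability theorem \cite{Va} states that $GL_n(\cR)\cap E(\cR,\mathfrak a)=E_n(\cR,\mathfrak a)$. Hence $U',V'\in\Gamma$.

\emph{A real path.} Let $w>0$ be the unit vector with $\Delta(\rho)w=0$. For any graph $M$ of determinant $\delta$, the kernel of $M(\rho)$ is spanned by a vector $w_M\ge0$, and $x\mapsto x(\rho)w_M$ is a positive functional on the cokernel. So the matrix $V(\rho)$ of an order isomorphism matches these vectors up to a positive factor. By Lemma~\ref{lem:approx}, the same holds for routes. Therefore $\hat V$ belongs to
\[
\cG_w=\{g\in\cG: g(\rho)w\in\R_{>0}w\}.
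\]
The group $\cG$ acts on the sphere of rays in $\R^n$, and the orbit map of $w$ has the local section $z\mapsto I+(t/\rho)^Nzw^T$, for $z\perp w$. So $\cG\to S^{n-1}$ is a fibre bundle with fibre $\cG_w$. Since $\cG$ is path-connected and $S^{n-1}$ is simply connected, $\cG_w$ is path-connected.

Let $V_s$ be a path in $\cG_w$ from $I$ to $\hat V$, and put $U_s=\Delta V_s^{-1}\Delta^{-1}$. The columns of $\operatorname{adj}\Delta(\rho)$ are multiples of $w$, so $\Delta V_s^{-1}\operatorname{adj}\Delta$ vanishes at $\rho$. Division by $t-\rho$ is a bounded operator on the elements of $\cW$ that vanish at $\rho$, and $\delta/(t-\rho)$ is a unit of $\cW$. Hence $U_s$ is a continuous path in $\cG$ from $I$ to $\hat U$, and $U_s\Delta V_s=\Delta$.

\emph{Rounding.} Choose points $(U_j,V_j)$, $0\le j\le k$, along the path, including its ends, such that $|U_{j+1}U_j^{-1}|<\eta$ and $|V_j^{-1}V_{j+1}|<\eta$. By Lemma~\ref{lem:round}(1), there are $g_j,g_j'\in\Gamma$ with
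\[
b_j:=g_jb_AU_j^{-1}\in\cB,\qquad b_j':=V_j^{-1}b_A'g_j'\in\cB .
\]
We can take $(g_0,g_0')=(I,I)$. We can also take $(g_k,g_k')=(U',V')$, which gives $b_k=b_B$ and $b_k'=b_B'$. Now
\[
g_jM_0g_j'=b_j\Delta b_j'=\Delta+O(\eta),
\]
and both $|g_{j+1}g_j^{-1}|$ and $|g_j'^{-1}g_{j+1}'|$ are less than $4c_0\eta$. Factor these quotients by Lemma~\ref{lem:round}(2). We obtain a sequence of elementary operations of size $O(\sqrt\eta)$ from $M_0$ to $M_1$. It stays within $O(\sqrt\eta)$ of $\Delta$, and its product is $(U',V')$. Lemma~\ref{lem:small} concludes the proof.\qed

\section{Reducible matrices}\label{app:red}

\subsection{Changing a diagonal block}
For matrices $A_1,A_2$ over $\Z_+$ and $X$ over $\Z_+[t]$, put
\[
M_X=\begin{pmatrix}I-tA_1&-X\\0&I-tA_2\end{pmatrix}.
\]
(In this appendix $A_1,A_2$ denote blocks, not Baker's matrices.) An ESSE $(R,S)$ on one diagonal block extends to a chain on $M_X$: replace that block by $\sm{0&R\\tS&0}$ and eliminate the old vertices. For the second block, $X$ becomes $XR$. For the first block, it becomes $tSX$. The extension induces $x\mapsto xR$ on the module of that block and the identity on the module of the other.

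In particular, the ESSE $(A_1,I)$ realizes the rescaling $\diag(t^{-1}I,I)$ from $M_X$ to $M_{tX}$. We may therefore allow Laurent polynomials in $X$. With this convention, every realizable isomorphism on either block extends.

We also see, by induction on the size, that every matrix is SSE to a recurrent one. Delete the vertices without incoming or without outgoing edges, take for $A_1$ a component that no edge enters from outside, and apply the induction hypothesis to $A_2$.

\subsection{A cancellation property}
A commutative monoid is \emph{separative} if $a+c=b+c$ implies $a=b$ whenever $c\le ma$ and $c\le mb$ for some $m$. Here $\le$ means ``is a summand of''. Let $\cM$ be the monoid of pairs $(X,T)$ of matrices over $\Z_+[t^{\pm1}]$, both of the shape of $X$, modulo the additive relations
\[
(\xi,0)=(tA_1\xi,0),\qquad(0,\xi)=(0,tA_1\xi),\qquad(\xi,0)=(t\xi A_2,\xi).
\]

\begin{lemma}\label{lem:sep}
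If $A_1$ is irreducible, then $\cM$ is separative.
\end{lemma}
\begin{proof}
The first two relations say that the columns of $X$ and $T$ are taken in the positive cone $L^+$ of the dimension module of $A_1^T$. Let $p$ be the period of $A_1$.

If $A_1$ is a cycle, then $L^+$ is the free commutative monoid on $\Z/p$. So $\cM$ has generators $v_{j,s},v'_{j,s}$, with $s\in\Z/p$, and relations $v_{j,s}=v'_{j,s}+\sum_k(A_2)_{jk}v_{k,s+1}$. This is the monoid of a finite graph, in which each vertex other than a sink is the sum of the ends of its outgoing edges. Such monoids are separative by a theorem of Ara, Moreno and Pardo \cite[Theorem~6.3]{AMP}.

Otherwise $A_1$ has spectral radius $\lambda>1$. On each phase, a nonzero element is positive exactly when its Perron functional is positive. So every $f\in\Z[t^{p}]$ with $f(1/\lambda)>0$ preserves $L^+$ and acts on $\cM$, additively in $f$. Let $a,b,c,m$ be as in the definition. Then $ma+a=ma+b$ and $mb+a=mb+b$. It follows that $2ma=2mb$ and $(2m+1)a=(2m+1)b$. Choose $h\in\Z[t^p]$ with $\frac1{2m+1}<h(1/\lambda)<\frac1{2m}$, and put $f=(2m+1)h-1$ and $f'=1-2mh$. Both act on $\cM$, and $2mf+(2m+1)f'=1$. Hence
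\[
a=f\cdot2ma+f'\cdot(2m+1)a=f\cdot2mb+f'\cdot(2m+1)b=b.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:red}}
A conjugacy restricts to the components and to their phases, and these restrictions induce the $\phi_\pi$. This gives the necessity.

For the converse, we use induction on the number of components. Suppose first that $A$ is irreducible. A conjugacy realizing one $\phi_\pi$ extends to the other phases by commuting with the shift. The extension induces $\phi$, because $I_\pi$ generates $G_A$.

Otherwise write $A=\sm{A_1&X_0\\0&A_2}$ with $A_1$ irreducible, and decompose $B$ accordingly. By induction, $\phi$ is realizable on the submodule $G_{A_2}$ and on the quotient $G_{A_1}$. Extend the inverses of these two maps as above. This reduces us to an order isomorphism from the cokernel of $M_X$ to that of $M_Y$ which is the identity on $G_{A_2}$ and on $G_{A_1}$. Here $X$ and $Y$ are integer matrices times powers of $t$. Multiplying $X$ or $Y$ on the right by $tA_2$ is a block move. After doing so and rescaling both, we may assume that $X=tX_0$, $Y=tY_0$ and $B=\sm{A_1&Y_0\\0&A_2}$.

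For large $k$, the maps $\phi$ and $\phi^{-1}$ are represented by $t^kR$ and $t^kS$, where
\[
R=\begin{pmatrix}A_1^k&Z\\0&A_2^k\end{pmatrix},\qquad S=\begin{pmatrix}A_1^k&Z'\\0&A_2^k\end{pmatrix}
\]
are nonnegative integer matrices with $AR=RB$, $RS=A^{2k}$ and $SR=B^{2k}$. Put $\zeta=t^kZ$ and $\Sigma=\sum_{i<k}(tA_2)^i$, and consider the following elements of $\cM$:
\[
a=(X,\zeta+\zeta\Sigma),\qquad b=(Y,X\Sigma+\zeta\Sigma),\qquad c=(\zeta,0).
\]
The corner of $AR=RB$ reads $tA_1\zeta+X(tA_2)^k=(tA_1)^kY+t\zeta A_2$. Together with $(X,0)=(X(tA_2)^k,X\Sigma)$ and $c=(t\zeta A_2,\zeta)$, it gives $a+c=b+c$.

The corner of $RS=A^{2k}$ gives $(\zeta(tA_2)^k,0)\le2k(X,0)$. As $c=(\zeta(tA_2)^k,\zeta\Sigma)$, we get $c\le2ka$. The corner of $SR=B^{2k}$ gives $c\le2k(Y,0)\le2kb$. By Lemma~\ref{lem:sep}, $a=b$.

So a finite sequence of the defining relations of $\cM$ leads from $a$ to $b$. On the first coordinate, the first relation is a right block move and the third is a left block move. The second coordinate records the left moves. We obtain a chain with $U_1M_XV_1=M_Y$, where
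\[
U_1=\sm{I&\Xi\\0&I},\qquad \Xi=X\Sigma-\zeta-(I-tA_1)W
\]
for some Laurent matrix $W$. Put $\Sigma_1=\sum_{i<k}(tA_1)^i$ and $\Psi=\sm{\Sigma_1&W\\0&\Sigma}$. Then $U_1^{-1}-t^kR=M_X\Psi$, and so
\[
M_X(V_1-t^kR)=(U_1^{-1}-t^kR)M_Y=M_X\Psi M_Y .
\]
Hence $V_1-t^kR=\Psi M_Y$, and the chain induces $\phi$.\qed

\section{Computing with isomorphisms}\label{app:comp}

We identify the phases of $A$ and $B$ through $\beta$, and take $d$ to be a common multiple of all the periods. The homomorphisms $G_A\to G_B$ that map each $I_\pi$ into $I_\pi$ are the maps $x\mapsto t^{dk}xR$, where $R$ is an integer matrix, $AR=RB$, and the block $R_{\pi\pi'}$ vanishes unless $\pi'$ is accessible from $\pi$. These matrices $R$ form a computable lattice.

\begin{proof}[Proof of Lemma~\ref{lem:order}]
The signs of an order isomorphism are positive. For the converse, by symmetry, it is enough to show that $RB^{dk}\ge0$ for large $k$. We have
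\[
\sum_k(k+1)RB^{dk}z^k=(I-zA^d)^{-1}R\,(I-zB^d)^{-1}.
\]
Consider the block $(\pi,\pi')$, with $\pi'$ accessible from $\pi$. Let $\alpha$ be the largest spectral radius of the diagonal blocks of $A^d$ that lie between $\pi$ and $\pi'$. Let $e$ be the largest number of blocks of radius $\alpha$ in a totally ordered set of phases between $\pi$ and $\pi'$. These numbers are the same for $B$.

Expand both resolvents as sums over sequences of phases. The diagonal blocks are primitive, so the only possible pole in $|z|\le1/\alpha$ is $1/\alpha$, and its order is at most $e+1$. A term has order $e+1$ only if it passes through a diagonal block of $R$, at a phase of radius $\alpha$. In the leading coefficient of such a term, this block stands between two Perron projections, and this product is positive by the hypothesis on the signs. All other factors are nonnegative.

At least one such term is strictly positive. Indeed, refine a totally ordered set that achieves $e$ to a maximal one. Consecutive phases are then joined by edges in both $A^d$ and $B^d$. So every entry of the block has a pole of order $e+1$ with positive leading coefficient, and its coefficients are eventually positive.
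\end{proof}

As in \cite{KR88,BSt}, the last ingredient is the work of Grunewald and Segal \cite[Algorithm~B and Corollary~4]{GS}. It gives an algorithm for generators of an explicitly given arithmetic group, and an algorithm for the isomorphism of modules that are finitely generated over $\Z$. For the passage to the semisimple quotient, compare \cite{BHJ}.

\begin{proof}[Proof of Lemma~\ref{lem:units}]
Let $F$ be the left $E$-module of the homomorphisms described above. We have $E=\Lambda[\alpha^{-1}]$ and $F=F_0[\alpha^{-1}]$. Here $\Lambda$ and $F_0$ are the images of the lattices of integer matrices, and $\alpha=A^d$ is central in $\Lambda$. Let $J$ be the radical of the finite-dimensional algebra $E\otimes\Q$. Bars denote images modulo $J$, or modulo $J(F\otimes\Q)$. An element of $E$ is a unit if and only if its image in $\bar E$ is a unit.

\emph{The semisimple part.} Consider the left $\bar\Lambda$-lattices $L\subset\bar E$ with $L[\alpha^{-1}]=\bar E$. Call $L$ and $L'$ adjacent if $\alpha L\subset L'\subset\alpha^{-1}L$. Each lattice has a computable finite set of neighbours. The resulting graph is connected, as the lattices $L'+\alpha^kL$, $k\in\Z$, show. The group $\bar E^\times$ acts on it by right multiplication, and its orbits are the isomorphism classes of lattices. By the Jordan--Zassenhaus theorem there are finitely many.

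Explore the graph from $\bar\Lambda$, keeping one lattice in each isomorphism class, until every neighbour of a kept lattice is isomorphic to a kept lattice. This process ends, with representatives $L_1,\dots,L_s$ of all the orbits. By connectedness, $\bar E^\times$ is generated by the stabilizers of the $L_i$, together with one element for each neighbour of each $L_i$, carrying it to its representative. The stabilizers are the arithmetic groups $\operatorname{Aut}_{\bar\Lambda}(L_i)$. So we can compute generators of $\bar E^\times$, and we lift them to $E^\times$.

\emph{The radical.} The kernel of $E^\times\to\bar E^\times$ is filtered by the groups $1+J_i$, where $J_i=J^i\cap E$. The successive quotients are the additive groups $J_i/J_{i+1}$. The group $J_i/mJ_i$ is the localization at $\alpha$ of the finite group $(J^i\cap\Lambda)/m(J^i\cap\Lambda)$, hence a quotient of it. It therefore suffices to add the elements $1+x$, for $x$ in a $\Z$-basis of each $J^i\cap\Lambda$.

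\emph{Existence.} Suppose that a compatible isomorphism exists. Then it generates $F$ freely, so $\bar F\cong\bar E$, and every element of $F$ whose image generates $\bar F$ is a compatible isomorphism. Now $\bar F\cong\bar E$ if and only if $\bar F_0$ is isomorphic to some $L_i$. If this fails, we answer no. Otherwise we obtain a generator of $\bar F$, lift it to $F$, and test this one element. The test asks whether it has a rational inverse that becomes integral after multiplication by some power of $\alpha$. This is decidable, because these multiples are eventually periodic modulo the lattice.
\end{proof}

\end{document}
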